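\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\vphi}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}\newcommand{\E}{\mathbb E}\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}

\begin{document}
\title{Classification of non-tracial free graph algebras with their states}
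\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Hartglass and Nelson proved that the von Neumann algebra of a finite, connected, edge-weighted graph is a free Araki--Woods factor plus atoms, provided the weights of its closed paths generate a non-trivial group $H$. We lift this classification to the underlying C*-algebras and extend it to all countable graphs. A complete invariant for state-preserving isomorphism consists of a free $\Z[H]$-module with a trace, together with data recording the unit and the characters. All of it is read directly from the graph. In particular, non-tracial almost periodic free Araki--Woods C*-algebras with their free quasi-free states are classified by $H$ alone. Taking weak closures gives the Hartglass--Nelson theorem with no finiteness assumption and for exactly the vertex masses for which it can hold.
\end{abstract}

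\section*{Introduction}

Let $\Gamma=(V,E)$ be a connected graph with an edge weighting $\mu$ satisfying $\mu(e^\op)=\mu(e)^{-1}$. Hartglass and Nelson \cite{HN} associate to it a C*-algebra $\cS(\Gamma,\mu)$, generated by vertex projections and generalized circular elements, and a von Neumann algebra $\cM(\Gamma,\mu)$. Let $H<\R^+$ be generated by the weights of closed paths, and set $\gamma(v):=\sum_{s(e)=v}\mu(e)$. Their main theorem states that if $\Gamma$ is finite and $H$ is non-trivial, then for a suitable functional $\vphi$ and up to normalization
\begin{equation}\tag{$*$}\label{eq:HN}
(\cM(\Gamma,\mu),\vphi)\cong (T_H,\vphi_H)\oplus\bigoplus_{\gamma(v)<1}\C ,
\end{equation}
where $(T_H,\vphi_H)$ is Shlyakhtenko's free Araki--Woods factor with its free quasi-free state \cite{Shl97}. They applied this to free products of finite-dimensional algebras in \cite{HN2}.

We determine how much of the graph is remembered before the weak closure is taken. Let $\cA_H\subset T_H$ be the C*-algebra generated by infinitely many free generalized circular elements of each eigenvalue in $H$. When $V$ is finite and $\gamma>1$ everywhere, we obtain a state-preserving isomorphism with a reduced free product (Theorem~\ref{thm:model}):
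\[
(\cS(\Gamma,\mu),\vphi)\cong(\C^V,\vphi)*(\cA_H,\vphi_H).
\]
Already for one vertex this says that Shlyakhtenko's classification of almost periodic free Araki--Woods factors holds for the C*-algebras with their states.

Our main result, Theorem~\ref{thm:main}, classifies the pairs $(\cS(\Gamma,\mu),\vphi)$ for \emph{all} countable connected graphs with $H$ non-trivial. The graphs need not be locally finite and the algebras need not be simple. The principal invariant is the free $\Z[H]$-module on $\{v\colon\gamma(v)>1\}$ with its pairing against $\vphi$; no particular basis is remembered. Theorem~\ref{thm:allmasses} extends the classification to arbitrary summable vertex masses. Along the way we prove \eqref{eq:HN} for countable graphs and find precisely which vertex masses give the free quasi-free state (Theorem~\ref{thm:vN}). The main theorem of \cite{HN} is not used.

The closest C*-algebraic precedents are tracial. Hartglass and Penneys \cite{HP} and Hartglass \cite{Har} computed the K-theory and ideal structure of tracial free graph C*-algebras. Hirshberg and Phillips \cite{HiP} found isomorphisms between infinite reduced free products. Building on OpenAI's isomorphism of the free group factors \cite{OAI}, Shlyakhtenko \cite{Shl26} showed that the C*-algebra of $n\geq2$ free semicirculars does not depend on $n$. As in \cite{OAI,Shl26}, we absorb a new generator using automorphisms that nearly fix the old ones. Our automorphisms have a different source, which requires $H\neq\{1\}$; we do not treat the tracial case.

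The idea is as follows. A cycle of weight different from $1$ produces an isometry $a$ of modular eigenvalue $\lambda<1$ and a semicircular element $X$ free from it. The rescaled corner $\lambda^{-k/2}a^{*k}Xa^k$ is again semicircular and free from $a$, as in the matricial models of \cite{Shl97}. Exchanging this corner with a new generator changes $X$ by only $O(\lambda^{k/2})$ \emph{in norm}. This lets us add edges to $\Gamma$ until every permissible edge occurs infinitely often. An Elliott intertwining, supported by comparison theory in the centralizer, then realizes every isomorphism of invariants.

Section~\ref{sec:prelim} fixes notation and lists the results we quote. Section~\ref{sec:ideal} studies the ideal generated by the edges, and Section~\ref{sec:tools} contains the exchange and absorption lemmas. We add edges in Section~\ref{sec:sat} and prove the theorems in Section~\ref{sec:class}. An application to subfactors is in the Appendix.

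\section{Preliminaries}\label{sec:prelim}

\subsection{Ground rules}

A \emph{weighted graph} consists of countable sets $V$ and $E$, source and target maps $s,t$, an involution $e\mapsto e^\op$ reversing edges, and $\mu\colon E\to\R^+$ with $\mu(e^\op)=\mu(e)^{-1}$. A \emph{loop} is an edge with $s(e)=t(e)$. It is \emph{self-adjoint} if $e=e^\op$. Weights are extended multiplicatively to paths.

Let $A=c_0(V)$, with minimal projections $p_v$. The creation operators on the Fock module of $\Gamma$ satisfy $\ell(e)=p_{s(e)}\ell(e)p_{t(e)}$ and $\ell(e)^*\ell(f)=\delta_{e,f}p_{t(e)}$. Following \cite{HN}, set
\[
Y_e:=\ell(e)+\sqrt{\mu(e)}\,\ell(e^\op)^*,\qquad \cS=\cS(\Gamma)=\cS(\Gamma,\mu):=C^*(A,Y_e\colon e\in E),
\]
and let $\E\colon\cS\to A$ be the vacuum expectation. A \emph{mass function} is a summable $m\colon V\to\R^+$. It defines a functional $\vphi=\vphi\circ\E$ by $\vphi(p_v)=m_v$. The GNS representation is the Fock representation, so it is faithful and the weak closure $\cM=\cM(\Gamma,\mu)$ does not depend on $m$. For a projection $p$ we write $\vphi^p=\vphi(p\,\cdot\,p)/\vphi(p)$.

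An element $x$ is an \emph{eigenoperator} of eigenvalue $h$ if $\vphi(xy)=h\vphi(yx)$ for all $y$. The computation in \cite[Proposition 2.4]{HN} involves finitely many edges at a time and works for any masses. It shows that $Y_e$ has eigenvalue
\[
h_e:=\mu(e)\,m_{s(e)}/m_{t(e)} .
\]
Consequently $\vphi$ is faithful and almost periodic on $\cM$. Once $m$ is fixed, an edge is specified by its \emph{type} $(s(e),t(e),h_e)$. We mostly use the normalization $X_e:=\sqrt{m_{s(e)}}\,Y_e$.

We call $m$ \emph{admissible} if $h_e\in H$ for every $e$. The functionals of \cite{HN} are admissible. For connected $\Gamma$ and non-trivial $H$, admissible mass functions always exist: arrange $h_e=1$ on a spanning tree, and then multiply the individual masses by small elements of $H$ to make them summable.

\textbf{Throughout, $\Gamma$ is connected, $H\neq\{1\}$, and $m$ is admissible unless stated otherwise.} Auxiliary graphs need not be connected.

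By faithfulness, families with the same $*$-moments generate isomorphic C*-algebras. An isomorphism preserving the functionals extends to the weak closures and preserves eigenvalues. For two graphs with the same vertices and masses, $\Gamma_1\simeq\Gamma_2$ means that there is a $\vphi$-preserving isomorphism $\cS(\Gamma_1)\to\cS(\Gamma_2)$ fixing $A$ pointwise.

\subsection{Free Araki--Woods algebras}

A generalized circular element of eigenvalue $h$ is $\ell(\xi)+\sqrt h\,\ell(\eta)^*$ with $\xi,\eta$ orthonormal. Fix a $*$-free family $\cY$ containing countably infinitely many such elements for each $h\in H$. Put $\cA_H:=C^*(1,\cY)$, with vacuum state $\vphi_H$. By \cite{Shl97}, its weak closure is $(T_H,\vphi_H)$, the eigenvalues of $\vphi_H$ form the group $H$, and the centralizer of $\vphi_H$ in $T_H$ is a factor.

\subsection{Edge families}

Consider a von Neumann algebra with a faithful normal positive functional $\vphi$, and a C*-subalgebra $D$ generated by eigenoperators. Let $\E_D$ be the $\vphi$-preserving expectation onto $W^*(D)$. Let $(p_v)$ be projections in $D$ which lie in the centralizer and sum to $1$, and take a weighted graph on this index set, with masses $\vphi(p_v)$. Operators $Z_f=p_{s(f)}Z_fp_{t(f)}$ with $Z_f^*=\sqrt{h_f}Z_{f^\op}$ form an \emph{edge family over $D$} if they are $W^*(D)$-valued semicircular \cite{Shl99} (only the second order cumulants are non-zero) and
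\[
\E_D(Z_f^*dZ_g)=\delta_{f,g}\,\vphi(p_{s(f)}d)\,p_{t(f)}\qquad(d\in D).
\]
By the cumulant characterization of freeness \cite[Section 3]{NSS}, this holds exactly when $(Z_f)$ has the same distribution over the vertex algebra as $(X_f)$ and is free from $D$ over the vertex algebra. Different pairs $\{Z_f,Z_{f^\op}\}$ are then free over the vertex algebra. For example, the edges outside a subgraph form an edge family over the algebra generated by $A$ and that subgraph. We usually list only one member of each opposite pair.

The $D$-bimodule spanned by an edge family is again semicircular. If $a=p_{s(f)}a$, $b=p_{t(f)}b$, $a'$ and $b'$ lie in $D$, and $a$ has eigenvalue $\alpha$, then
\begin{equation}\label{eq:cov}
\E_D\big((a^*Z_fb)^*\,d\,(a'^*Z_gb')\big)=\delta_{f,g}\,\alpha\,\vphi(d\,a'^*a)\,b^*b'.
\end{equation}
Applying this also to adjoints gives the following.

\begin{lem}\label{lem:cut}
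Let $f\neq f^\op$. Let $a\in p_{s(f)}D$ and $b\in p_{t(f)}D$ be partial isometries of eigenvalues $\alpha$ and $\beta$. Suppose that $a^*a$ and $b^*b$ belong to a possibly different system of vertex projections in $D$. Then $\alpha^{-1/2}a^*Z_fb$ is an edge over $D$ from $a^*a$ to $b^*b$, of eigenvalue $\alpha^{-1}h_f\beta$. A collection of such edges is an edge family if any two of them either come from different pairs $\{f,f^\op\}$, or come from the same $f$ and satisfy $a'^*a=0$ or $b^*b'=0$.
\end{lem}

\subsection{Results quoted from the literature}

The free Poisson law of rate $r$ has an atom of mass $\max(0,1-r)$ at $0$ and otherwise has a density with support $[(1-\sqrt r)^2,(1+\sqrt r)^2]$. Rates add under free convolution. If $r\geq1$, a homeomorphism of the support carries this law to a semicircle law. We use the following facts.

\begin{enumerate}[(F1)]
\item The elements $Y_eY_e^*$ with $s(e)=v$ are free in $(p_v\cS p_v,\vphi^{p_v})$ and have free Poisson laws of rates $\mu(e)$. This follows from the Wick formula; see \cite[Section 2]{HN}.

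\item If $\mu(e)>1$ and $Y_e=|Y_e^*|u$ is the polar decomposition, then $C^*(A,|Y_e^*|)$ and $C^*(A,u)$ are free over $A$. For a loop this is \cite[Theorem 4.8]{Shl97}. For other edges, the centered part of $C^*(A,u)$ compresses to zero under $p_{s(e)}$. So the only alternating words to check are $bu$, $u^*b$ and $u^*bu$, with $b$ centered in the first algebra, and these have expectation zero.

\item If $P,Q$ are free projections whose traces sum to more than $1$, then $P+Q$ is invertible (\cite{Dyk}; see \cite[Section 2.3]{Har}).

\item If all closed paths of a connected graph have weight $1$, then $K_0$ of its C*-algebra is free abelian on the vertex projections (\cite{HP}, \cite[Section 2.2]{Har}). The finite case gives the countable case by continuity of $K_0$.

\item Let $N$ be the reduced free product of a sequence of unital C*-algebras with faithful traces, infinitely many of which contain a unitary of trace zero. Then $N$ is simple, has stable rank one, and has strict comparison \cite[Theorems 2.8 and 3.1]{Rob}. That is, $d_\tau(a)<d_\tau(b)$ implies Cuntz subequivalence $a\precsim b$ in the stabilization, where $d_\tau$ is the trace of the support projection.

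\item If $J$ has stable rank one and $a,b\in J_+$ are Cuntz equivalent, then $\overline{aJ}\cong\overline{bJ}$ as Hilbert modules \cite[Theorem 3]{CEI}. Hence some $y\in J$ satisfies $y^*y=b$ and $\overline{yy^*J}=\overline{aJ}$.

\item $(\ell^\infty(W),\phi)*(T_H,\vphi_H)\cong(T_H,\vphi_H)$ for any countable set $W$ and faithful normal state $\phi$ (\cite[Corollary 5.5]{Shl97}, \cite[Proposition 1.4]{HN}).

\item Compressing $(T_H,\vphi_H)$ by a non-zero projection in the centralizer gives $(T_H,\vphi_H)$. Conversely, let $\phi$ be a faithful normal almost periodic state on $M$, and let $p\in M^\phi$ have the same central support $z$ in $M^\phi$ and in $M$. If $(pMp,\phi^p)\cong(T_H,\vphi_H)$, then $(zM,\phi^z)\cong(T_H,\vphi_H)$ \cite[Lemmas 3.1 and 3.2]{HN}.
\end{enumerate}

\section{The Edge Ideal}\label{sec:ideal}

Let $\cI\subset\cS$ be the closed ideal generated by the edges, and put
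\[
V_+:=\{v\colon\gamma(v)>1\},\qquad V_-:=V\setminus V_+,\qquad A_+:=c_0(V_+),\qquad p_+:=\sum_{v\in V_+}p_v .
\]
If $v\in V_+$, then by (F1) some finite sum $\sum Y_eY_e^*$ is invertible in $p_v\cS p_v$, so $p_v\in\cI$.

\emph{Every edge has an endpoint in $V_+$.} Indeed, suppose both endpoints of $e$ lie in $V_-$. Then $\mu(e)=1$, and $e,e^\op$ are the only edges leaving these endpoints. Connectedness forces $E=\{e,e^\op\}$, so that $H=\{1\}$.

\subsection{Unrolling the graph}

Let $\K$ be the compact operators on $\ell^2(H\times\N_0)$, with matrix units $\ve_{ij}$. For $i=(h,n)$ write $|i|=h$, and put $o=(1,0)$. We identify $\cS$ with $\cS\otimes\ve_{oo}$ and extend $\vphi$ to the weight
\[
\tau(x\otimes\ve_{ij}):=\delta_{i,j}|i|\,\vphi(x)
\]
on $\cS\otimes\K$. Then $\ve_{ij}$ has eigenvalue $|i|/|j|$. Let $\cC$ and $\cJ$ be the fixed point algebras of the modular group in $\cS\otimes\K$ and $\cI\otimes\K$. On these algebras $\tau$ is a faithful, densely defined, lower semicontinuous trace.

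The modular group extends to an action of the compact dual of $H$. Averaging over it shows that $\cC=\widetilde\cS\otimes\K(\ell^2(\N_0))$, where $\widetilde\cS$ is generated by the elements $p_v\otimes\ve_{h,h}$ and $Y_e\otimes\ve_{h,hh_e}$. By the Wick formula, $\widetilde\cS$ is the algebra of the \emph{covering graph} $\widetilde\Gamma$. This graph has vertex set $V\times H$ and, for each $e$ and $h$, an edge of weight $\mu(e)$ from $(s(e),h)$ to $(t(e),hh_e)$. Its edge ideal corresponds to $\cJ$, and its closed paths all have weight $1$. It is connected, because the weights of closed paths at any vertex of $\Gamma$ exhaust $H$.

The next lemma is a variant of the ideal computation in \cite{Har}.

\begin{lem}\label{lem:full}
For $x\in V_+$, each $p_x\otimes\ve_{ii}$ is full in $\cJ$. For $x,v\in V_+$ and $h\in H$, there are finitely many $a_k\in p_x\cS p_v$ of eigenvalue $h$ with $\sum_k a_k^*a_k=p_v$.
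\end{lem}

\begin{proof}
Let $J$ be a closed ideal of $\widetilde\cS$, and let $e\neq f$ be edges of $\widetilde\Gamma$ with a common source. Suppose $Y_e\in J$ and $Y_f\notin J$. We work in the corner at this source. The image of $b=Y_fY_f^*$ modulo $J$ has a spectral value $t>0$. Choose $\delta>0$ and a non-zero spectral projection $P$ of $Y_eY_e^*$ with $Y_eY_e^*\geq\delta P$. The law of $b$ has no atom at $t$. So there are a continuous $g\geq0$ with $g(t)=0$ and a spectral projection $Q$ of $b$ such that $Q\leq g(b)$ and the normalized traces of $P$ and $Q$ sum to more than $1$. By (F1) and (F3), $Y_eY_e^*+g(b)$ is invertible. Its image modulo $J$ is not, a contradiction.

By connectedness, an ideal containing a vertex projection therefore contains every edge. This proves the first claim. In particular $p_v\otimes\ve_{1,1}$ lies in the ideal generated by $q=p_x\otimes\ve_{1/h,1/h}$, so it is a finite sum $\sum c_k^*c_k$ with $c_k\in q\widetilde\cS(p_v\otimes\ve_{1,1})$. Write $c_k=a_k\otimes\ve_{1/h,1}$.
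\end{proof}

\subsection{Tracking the atoms}

We handle $V_-$ with a free version of the Bartlett decomposition of a Gaussian matrix.

\begin{lem}\label{lem:GS}
Let $v\in V_-$, and list the edges with source $v$ as $e_1,e_2,\ldots$.
\begin{enumerate}[(1)]
\item There are partial isometries $u_j\in p_v\cM$ of eigenvalue $h_{e_j}$ with $u_j^*u_j=p_{t(e_j)}$, whose ranges are orthogonal and sum to the join of the ranges of the $X_{e_j}$. They lie in $\cI$, except possibly for the last one when the list is finite and $\gamma(v)=1$.
\item The algebra $C^*(A_+,X_{e_i}^*X_{e_j}\colon i,j\geq1)$ is generated by $A_+$ and an edge family over $A_+$ with vertex set $V_+$ and eigenvalues in $H$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $D_j=C^*(A,X_{e_1},\ldots,X_{e_j})$ and $q_0=p_v$. Recursively, let $W_j:=q_{j-1}X_{e_j}$ have polar decomposition $u_jR_j$, and set $q_j:=q_{j-1}-u_ju_j^*$.

Suppose $q_{j-1}\in D_{j-1}$ is a projection in the centralizer of mass $m_v(1-\sum_{i<j}\mu(e_i))$. Regard the minimal projections of $C^*(A,q_{j-1})$ as vertices. By Lemma~\ref{lem:cut}, $W_j$ is an edge over $D_{j-1}$ from $q_{j-1}$ to $p_{t(e_j)}$. Thus $R_j^2$ is a multiple of a free Poisson element of rate
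\[
\frac{\vphi(q_{j-1})}{h_{e_j}m_{t(e_j)}}=\frac{1-\sum_{i<j}\mu(e_i)}{\mu(e_j)}\geq1 .
\]
Hence $u_j^*u_j=p_{t(e_j)}$ and $\vphi(u_ju_j^*)=\mu(e_j)m_v$. Outside the stated exception the inequality is strict, so $R_j$ is invertible in its corner and $u_j\in D_j\cap\cI$. The induction continues. With $R_{ij}:=u_i^*X_{e_j}$ for $i<j$, we have $X_{e_j}=\sum_{i<j}u_iR_{ij}+u_jR_j$, and (1) follows.

For $i<j$ we obtain
\[
X_{e_i}^*X_{e_i}=\sum_{k<i}R_{ki}^*R_{ki}+R_i^2,\qquad X_{e_i}^*X_{e_j}=\sum_{k<i}R_{ki}^*R_{kj}+R_iR_{ij}.
\]
These equations can be solved recursively, so the algebra in (2) is $C^*(A_+,R_j,R_{ij})$. By Lemma~\ref{lem:cut}, suitable multiples of $R_{1j},\ldots,R_{j-1,j},W_j$ form an edge family over $D_{j-1}$. Compressing by $p_+$, we see that $p_+D_{j-1}p_+$, $R_{1j},\ldots,R_{j-1,j}$ and $R_j$ are free over $A_+$. Each $R_{ij}$ is a multiple of an edge of eigenvalue $h_{e_j}/h_{e_i}$. Continuous functional calculus replaces $R_j$ by a self-adjoint loop generating the same algebra.
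\end{proof}

For $v\in V_-$ put $r_v:=p_v-\sum_ju_ju_j^*$, and set $z:=1-\sum_{v\in V_-}r_v$. Each $r_v$ annihilates all edges. Therefore
\begin{equation}\label{eq:atoms}
\cM=z\cM\oplus\bigoplus_{v\in V_-}\C r_v,\qquad \E(r_v)=(1-\gamma(v))p_v,
\end{equation}
and $z\cM$ is the weak closure of $\cI$.

Call $v\in V_-$ \emph{split} if it has finite degree and $\gamma(v)<1$, and \emph{essential} otherwise. If $v$ is split, then $zp_v\in\cI$. If $v$ is essential, then $p_v\cI p_v$ is non-unital, so $zp_v\notin\cI$. Indeed, for infinite degree the partial sums of $\sum u_ju_j^*$ form a strictly increasing approximate unit. For finite degree, the strictly positive element $\sum_jY_{e_j}Y_{e_j}^*$ has spectrum $[0,4]$. In all cases $p_v\notin\cI$ for $v\in V_-$, and so $\cS/\cI\cong c_0(V_-)$.

\section{Technical Tools}\label{sec:tools}

\subsection{Exchanging two edges}

Let $(X_g)_{g\in F}$ be an edge family over $D$. Let $D_0$ be the span of the eigenoperators in $D$, and let $\cL=\operatorname{span}\{D_0X_gD_0\colon g\in F\}$. Write $x\perp y$ if $\E_D(y^*dx)=\E_D(ydx)=0$ for all $d\in D$.

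\begin{lem}\label{lem:swap}
Let $f\in F$. Let $Z\in\cL$ be an edge over $D$ of the same type as $X_f$, self-adjoint exactly when $X_f$ is, and not involving $X_f$ or $X_{f^\op}$. Suppose that for one member $g$ of each other opposite pair there are $a_g,b_g\in D_0$ with $X_g-a_gZb_g\perp Z$. Then $C^*(D,\cL)$ has a $\vphi$-preserving automorphism which fixes $D$ and satisfies
\[
X_f\mapsto Z,\qquad X_g\mapsto X_g+a_g(X_f-Z)b_g .
\]
\end{lem}

\begin{proof}
Let $\cL_1$ and $\cL_2$ be the $*$-closed $D_0$-bimodules generated by $Z$ and by $X_f$. Let $\cL_0$ be the orthogonal complement of $\cL_1+\cL_2$ in $\cL$ for the definite form $\E_D(y^*x)$. It is a bimodule. It consists of those $x$ with $\vphi(yx)=0$ for all $y\in\cL_1+\cL_2$. Since $\cL_1+\cL_2$ is $*$-closed and spanned by eigenoperators, $\cL_0$ is also $*$-closed. The hypothesis gives $\cL=\cL_0\oplus\cL_1\oplus\cL_2$.

As $Z$ and $X_f$ have the same covariances, exchanging them and fixing $\cL_0$ defines a $*$-preserving bimodule involution of $\cL$ that preserves the form. By semicircularity it preserves all moments with coefficients in $D$. It therefore extends to the required automorphism.
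\end{proof}

\subsection{An absorption criterion}

The following is a one-sided approximate intertwining; compare \cite[Section 2.3]{Ror} and \cite[Proposition 1.2]{Shl26}.

\begin{lem}\label{lem:absorb}
Let $\Gamma_2$ be obtained by adding edges to $\Gamma_1$. Suppose that for each new edge $f$ there are $\vphi$-preserving automorphisms $\alpha_k$ of $\cS(\Gamma_2)$ such that:
\begin{enumerate}[(1)]
\item $\alpha_k$ fixes $A$ and all new edges other than $f,f^\op$;
\item $\alpha_k(X_f)\in\cS(\Gamma_1)$;
\item $\alpha_k(b)\to b$ in norm for every $b\in\cS(\Gamma_1)$.
\end{enumerate}
Then $\Gamma_1\simeq\Gamma_2$.
\end{lem}

\begin{proof}
Write $B=\cS(\Gamma_1)$ and $C=\cS(\Gamma_2)$. Given finitely many new edges, apply the hypothesis to one pair at a time. At each step require that a given finite subset of $B$, and the images of the edges already treated, be nearly fixed. Approximating by polynomials, we conclude that any finite subset of $C$ can be moved arbitrarily close to $B$ while any finite subset of $B$ is nearly fixed. The automorphism doing so preserves $\vphi$ and fixes $A$.

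Take dense sequences $(b_i)$ in $B$ and $(c_i)$ in $C$, and put $\beta_0=\id$. Choose such an automorphism $\sigma_n$ and elements $b_{n,i}\in B$ with
\[
\|\sigma_n\beta_{n-1}^{-1}(c_i)-b_{n,i}\|<2^{-n}\qquad(i\leq n),
\]
where $\sigma_n$ moves $b_1,\ldots,b_n$ and all $b_{k,i}$ with $k<n$ by less than $2^{-n}$. Set $\beta_n=\beta_{n-1}\sigma_n^{-1}$. Then $\beta_n|_B$ converges pointwise to a $\vphi$-preserving embedding $\beta$ fixing $A$. Since $\|\beta(b_{n,i})-c_i\|\leq2^{1-n}$, it is onto.
\end{proof}

\section{Saturating the Graph}\label{sec:sat}

Let $\Gamma_+$ be the graph on $V_+$ with countably infinitely many edges $f\neq f^\op$ of each type in $V_+\times V_+\times H$. We show that all these edges can be added to $\Gamma$ without changing its algebra.

\subsection{Breaking ground}

As in \cite[Section 4]{HN}, we start from a shortest cycle of non-trivial weight.

\begin{lem}\label{lem:ground}
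There are $x\in V_+$, a subalgebra $D\supset A$ generated by eigenoperators, and a self-adjoint loop $X$ at $x$ over $D$, such that $\cS=C^*(D,X)$ and $p_xDp_x$ contains an isometry $a$ of eigenvalue $\lambda<1$.
\end{lem}

\begin{proof}
Let $e_1\cdots e_n$ be a shortest closed path of weight greater than $1$. Its vertices are distinct, and so are the $2n$ edges $e_i,e_i^\op$. Restart the path after the last $k\in\{0,\ldots,n-1\}$ that minimizes $\mu(e_1\cdots e_k)$. We may then assume $\mu(e_1\cdots e_k)>1$ for $1\leq k\leq n$. Put $x=s(e_1)\in V_+$.

By (F1), $Y_{e_1}=|Y_{e_1}^*|a_1^*$ with $a_1\in\cS$ and $a_1^*a_1=p_x$. Let $X$ be a semicircular generator of $C^*(p_x,|Y_{e_1}^*|)$ of variance $m_x$, and set
\[
D=C^*(A,\ a_1,\ X_f\colon f\neq e_1,e_1^\op).
\]
By (F2) and associativity of freeness, $X$ is a loop over $D$. Clearly $\cS=C^*(D,X)$.

Suppose $2\leq k\leq n$ and that $a_{k-1}\in C^*(A,a_1,X_{e_2},\ldots,X_{e_{k-1}})$ is a partial isometry from $p_x$ into $p_{s(e_k)}$ of eigenvalue $(h_{e_1}\cdots h_{e_{k-1}})^{-1}$. By Lemma~\ref{lem:cut}, $Z=a_{k-1}^*X_{e_k}$ is a multiple of an edge from $x$ to $t(e_k)$ of weight $\mu(e_1\cdots e_k)>1$. Thus $ZZ^*$ is invertible in its corner, and $a_k:=Z^*(ZZ^*)^{-1/2}$ continues the induction. Take $a=a_n$ and $\lambda=\mu(e_1\cdots e_n)^{-1}$.
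\end{proof}

\subsection{Filling in the edges}

\begin{prop}\label{prop:sat}
We have $\Gamma\simeq\Gamma\cup\Gamma_+$, where the edge sets are taken to be disjoint. There is a $\vphi$-preserving isomorphism $p_+\cS p_+\cong\cS(\Gamma_+)$ fixing $A_+$.
\end{prop}

\begin{proof}
\underline{\textbf{Step 1:}} Take $x,D,X,a,\lambda$ from Lemma~\ref{lem:ground}. Let $\Gamma_1$ be $\Gamma$ with infinitely many new self-adjoint loops at $x$. These loops and $X$ form an edge family over $D$. By \eqref{eq:cov},
\[
Z_k:=\lambda^{-k/2}a^{*k}Xa^k
\]
is a self-adjoint loop over $D$, and for $d\in D$
\[
\E_D(Z_kdX)=\lambda^{k/2}\vphi(da^k)a^{*k}=\E_D\big(Z_k\,d\,\lambda^{k/2}a^kZ_ka^{*k}\big).
\]
Let $f$ be a new loop. Lemma~\ref{lem:swap} gives an automorphism which fixes $D$ and the other new loops and satisfies
\[
X_f\mapsto Z_k,\qquad X\mapsto X+\lambda^{k/2}a^k(X_f-Z_k)a^{*k}.
\]
The elements $X_f,Z_k,X$ have the same law and hence the same norm. So $X$ moves by at most $2\lambda^{k/2}\|X\|$. Lemma~\ref{lem:absorb} yields $\Gamma\simeq\Gamma_1$.

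\medskip\noindent
\underline{\textbf{Step 2:}} Two self-adjoint loops $X',X''$ at a vertex amount to one circular loop $(X'+iX'')/\sqrt2$ of eigenvalue $1$. Pairing the new loops in this way, we regard $\Gamma_1$ as a subgraph of $\Gamma\cup\Gamma_+$.

Now let $D=\cS(\Gamma)$, and let $f\notin\Gamma_1$ have type $(v,w,h)$. By Lemma~\ref{lem:full}, choose finitely many $a_i\in p_xDp_v$ of eigenvalue $1$ and $b_j\in p_xDp_w$ of eigenvalue $h$, with $\sum a_i^*a_i=p_v$ and $\sum b_j^*b_j=p_w$. Choose circular loops $C_{ij}$ from distinct opposite pairs in $\Gamma_1\setminus\Gamma$, and put
\[
Z=\sum_{i,j}a_i^*C_{ij}b_j .
\]
By \eqref{eq:cov},
\[
\E_D(Z^*dZ)=\vphi(p_vd)p_w,\qquad \E_D(ZdZ^*)=h\vphi(p_wd)p_v,\qquad \E_D(ZdZ)=0.
\]
So $Z$ is an edge over $D$ of the same type as $f$. Moreover $C_{ij}-a_iZb_j^*\perp Z$, because $\E_D(ZdC_{ij})=0$ and
\[
\E_D(Z^*dC_{ij})=\vphi(da_i)b_j^*=\E_D(Z^*d\,a_iZb_j^*).
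\]
Lemma~\ref{lem:swap} sends $X_f$ to $Z\in\cS(\Gamma_1)$, and the only other edges it moves are the $C_{ij}$ and their opposites. We may choose these outside any given finite set. Lemma~\ref{lem:absorb} gives $\Gamma_1\simeq\Gamma\cup\Gamma_+$.

\medskip\noindent
\underline{\textbf{Step 3:}} No edge has both endpoints in $V_-$. Hence $p_+\cS(\Gamma\cup\Gamma_+)p_+$ is generated by the edges within $V_+$ and by the algebras in Lemma~\ref{lem:GS}(2), one for each $v\in V_-$. These come from disjoint sets of edges, so they are free over $A_+$. The corner is therefore the algebra of a countable graph on $V_+$ which contains $\Gamma_+$ and has all eigenvalues in $H$. At each vertex, its self-adjoint loops can be merged into the infinitely many circular loops of eigenvalue $1$ by taking real and imaginary parts and pairing again. The resulting graph is $\Gamma_+$.
\end{proof}

\subsection{A free product model}

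Choose sets $I_v\subset H\times\N_0$ containing $o$, for $v\in V_+$, such that
\[
L:=\sum_{v\in V_+}\sum_{i\in I_v}|i|\,m_v<\infty .
\]
Let $P=\bigoplus_{v\in V_+}p_v\otimes\K(\ell^2(I_v))$. Let $\cB$ be the hereditary subalgebra of $\cI\otimes\K$ generated by $P$, with the state $\omega=\tau/L$.

\begin{lem}\label{lem:model}
There is a state-preserving isomorphism, fixing $P$,
\[
\cB\cong C^*(P,\ P\cY P)\subset (W^*(P),\omega)*(T_H,\vphi_H).
\]
\end{lem}

\begin{proof}
In the free product, $\cY$ is a one-vertex edge family over $C^*(1,P)$. By Lemma~\ref{lem:cut}, suitable multiples of the elements
\[
(p_v\otimes\ve_{oi})\,y\,(p_w\otimes\ve_{jo})\qquad(y\in\cY,\ i\in I_v,\ j\in I_w)
\]
form an edge family on $V_+$. Its eigenvalues lie in $H$ and every type occurs infinitely often. So the corner of $C^*(P,P\cY P)$ under $p_+\otimes\ve_{oo}$ is $\cS(\Gamma_+)$. By Proposition~\ref{prop:sat} the same holds for $\cB$. Both algebras and both states are recovered from this corner using the matrix units of $P$, which are eigenoperators.
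\end{proof}

\section{Classifying the Algebras}\label{sec:class}

\subsection{Taking measurements}

Write $[h]$ for the element of the group ring $\Z[H]$ corresponding to $h\in H$. Define
\[
K:=\bigoplus_{v\in V_+}\Z[H]\,v,\qquad \tau\colon K\to\R,\qquad \tau([h]v):=h\,m_v .
\]
The group $\tau(K)$ is dense in $\R$. Translation by $h$ on $\ell^2(H\times\N_0)$ is a unitary $\rho_h$ of eigenvalue $h$. Conjugation by these unitaries makes $K_0(\cJ)$ a $\Z[H]$-module.

\begin{lem}\label{lem:K}
The algebra $\cJ$ is simple, has stable rank one and has strict comparison with respect to $\tau$. The map $v\mapsto[p_v]$ identifies $(K,\tau)$ with $(K_0(\cJ),\tau)$. Every $k\in K$ with $\tau(k)>0$ is the class of a projection. For projections $q,q'\in\cJ$, we have $[q']=[h][q]$ if and only if some $u\in\cI\otimes\K$ of eigenvalue $h$ satisfies $u^*u=q$ and $uu^*=q'$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:sat} and Lemma~\ref{lem:full}, the algebra of the covering graph of $\Gamma_+$ is a full hereditary subalgebra of $\cJ$. So (F4) computes $K_0(\cJ)$.

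Let $N$ be the corner at one vertex of that covering graph. It is the reduced free product of the algebras of the infinitely many loops at that vertex and of the corner of the remaining graph. Thus (F5) applies to $N$. Since $\cJ$ is separable and stable, it is the stabilization of its full corner $N$. This proves the first claim.

If $k=[q]-[q']$ has positive trace, then $q'$ is equivalent to a subprojection of $q$, whose complement has class $k$. Finally, stable rank one implies that projections with the same class are equivalent. The last claim follows because $u$ has eigenvalue $h$ exactly when $u\rho_h^*\in\cJ$.
\end{proof}

The ideal $\cI$ is unital exactly when $V$ is finite and has no essential vertices. In that case Lemmas~\ref{lem:GS} and~\ref{lem:K} give the class of its unit:
\begin{equation}\label{eq:unit}
[z]=\sum_{v\in V_+}v+\sum_{s(e)\in V_-}[h_e]\,t(e).
\end{equation}

A \emph{piece} is an algebra $B=\overline{a(\cI\otimes\K)a}$ with $0\neq a\in\cJ_+$ and finite \emph{mass} $d_\tau(a)$. A \emph{frame} of $B$ is a countable family of non-zero orthogonal projections in $B\cap\cJ$ whose finite sums form an approximate unit for $B$. The algebras $\cI$ and $p_v\cI p_v$ are pieces: take for $a$ a convergent positive combination of the relevant $Y_eY_e^*$. The algebra $\cB$ is also a piece.

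\begin{lem}\label{lem:frame}
Let $B$ be a non-unital piece. Let $(k_n)_{n\geq1}$ be an infinite sequence in $K$ such that the numbers $\tau(k_n)$ are positive and sum to the mass of $B$. Then $B$ has a frame $(q_n)$ with $[q_n]=k_n$.
\end{lem}

\begin{proof}
Since $\cJ$ is stable, it contains orthogonal projections $f_n$ of classes $k_n$. Put $b=\sum2^{-n}f_n$. As $B$ is non-unital, $0$ is an accumulation point of the spectrum of $a$. Hence $d_\tau((a-\delta)_+)<d_\tau(a)=d_\tau(b)$ for every $\delta>0$, and so $a\precsim b$. Symmetrically $b\precsim a$. Take $y$ as in (F6). The elements $q_n=2^nyf_ny^*$ are orthogonal projections equivalent to the $f_n$, and $\sum2^{-n}q_n=yy^*$ is strictly positive in $B$.
\end{proof}

Such sequences $(k_n)$ exist for any prescribed positive mass, because $\tau(K)$ is dense.

\subsection{Changing the basis}

From now on, primes refer to a second graph satisfying our standing assumptions.

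\begin{prop}\label{prop:lift}
Suppose $H=H'$, and let $\theta\colon K\to K'$ be a $\Z[H]$-module isomorphism with $\tau'\theta=\tau$. Let $B$ and $B'$ be pieces with frames $(q_n)$ and $(q_n')$ such that $\theta[q_n]=[q'_n]$ for all $n$. Then there is an isomorphism $(B,\tau)\to(B',\tau')$ sending each $q_n$ to $q_n'$.
\end{prop}

\begin{proof}
Fix $L$ larger than $\vphi(1)$, $\vphi'(1)$ and the mass of $B$. Since $H$ has arbitrarily small elements, we can choose non-unital models $P\subset\cB$ and $P'\subset\cB'$, both of mass exactly $L$. We identify them with the algebras in Lemma~\ref{lem:model}.

By an \emph{embedding} between such models we mean one that preserves states and eigenvalues. The centralizer $\cB\cap\cJ$ is a full hereditary subalgebra of $\cJ$, so its $K_0$-group is $K$. Thus an embedding $\cB\to\cB'$ induces a map $K\to K'$. This map is $\Z[H]$-linear. Indeed, fix $h$. For $k$ of sufficiently small positive trace, Lemma~\ref{lem:frame} represents both $k$ and $[h]k$ in $\cB$. The relation between them is witnessed by a partial isometry of eigenvalue $h$ in $\cB$, so it is preserved. Such $k$ generate $K$.

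\medskip\noindent
\underline{\textbf{Step 1:}} \emph{Embeddings in both directions.} By Lemma~\ref{lem:frame}, $\cB'$ has a frame $(q_{v,i})_{v\in V_+,i\in I_v}$ with classes $[\,|i|\,]\theta(v)$. Choose partial isometries $w_{v,i}$ of eigenvalue $|i|$ from $q_{v,o}$ to $q_{v,i}$. Then
\[
\phi(p_v\otimes\ve_{ij}):=w_{v,i}w_{v,j}^*
\]
defines a nondegenerate homomorphism $P\to\cB'$ preserving states and eigenvalues.

Fix a partition $\cY=\cY_1\sqcup\cY_2$ and eigenvalue-preserving bijections $\iota_k\colon\cY\to\cY_k$. Denote also by $\iota_k$ the induced endomorphisms of $\cB$ and $\cB'$. They fix $P$ and $P'$, so they act trivially on $K$ and $K'$. As $\iota_1(\cB')$ is free from $\cY_2$, the assignments
\[
\Phi|_P=\iota_1\phi,\qquad \Phi(y)=\iota_2(y)\quad(y\in\cY)
\]
define a map of the von Neumann algebraic free products. It restricts to a nondegenerate embedding $\Phi\colon\cB\to\cB'$, which induces $\theta$. Construct $\Psi\colon\cB'\to\cB$ from $\theta^{-1}$ in the same way.

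Let $\cG$ be the group generated by two kinds of automorphisms of $\cB$: the state-preserving ones fixing $P$, and those of the form $\Ad u$ for a unitary multiplier $u$ of eigenvalue $1$. It acts trivially on $K$. Define $\cG'$ similarly.

\medskip\noindent
\underline{\textbf{Step 2:}} \emph{We have $\Phi\cG\subset\cG'\Phi$, and symmetrically $\Psi\cG'\subset\cG\Psi$.} For $\Ad u$, use $\Ad\Phi(u)$. Now let $\alpha$ preserve the state and fix $P$. By nondegeneracy, $\cB'$ is generated by $\iota_1(\cB')$ and $\Phi(\cB)$. The identity $M*T=M*_Q(Q*T)$, valid for $Q\subset M$ with state-preserving expectation \cite[Proposition 4.1]{Hou}, gives
\[
W^*(\cB')=W^*(\iota_1(\cB'))\ *_{W^*(\Phi(P))}\ W^*(\Phi(\cB)).
\]
So $\alpha':=\id*(\Phi\alpha\Phi^{-1})$ restricts to a state-preserving automorphism of $\cB'$. It fixes $P'$ and satisfies $\alpha'\Phi=\Phi\alpha$.

\medskip\noindent
\underline{\textbf{Step 3:}} \emph{$\Psi\Phi$ is a point-norm limit of elements of $\cG$, and symmetrically for $\Phi\Psi$.} Put $\cY_3=\iota_2^2(\cY)$ and $\cB_0=C^*(P,P(\cY\setminus\cY_3)P)$. Then $\Psi\Phi$ agrees with $\iota_2^2$ on $\cY$ and maps $P$ nondegenerately into $\cB_0$.

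The algebra $\cB_0$ is the image of an embedding $\cB\to\cB$ fixing $P$. Both this embedding and $\Psi\Phi$ act trivially on $K$. By Lemma~\ref{lem:K}, there are partial isometries $w_v\in\cB_0$ of eigenvalue $1$ from $p_v\otimes\ve_{oo}$ to $\Psi\Phi(p_v\otimes\ve_{oo})$. The sum
\[
u=\sum_{v,i}\Psi\Phi(p_v\otimes\ve_{io})\,w_v\,(p_v\otimes\ve_{oi})
\]
converges strictly to a unitary multiplier of $\cB_0$, and hence of $\cB$. It has eigenvalue $1$, and $\Psi\Phi=\Ad u$ on $P$.

The automorphism $\beta=(\Ad u)*\id$ of $W^*(\cB_0)*W^*(\cY_3)$ restricts to an automorphism of $\cB$. It belongs to $\cG$, since $(\Ad u^*)\beta$ fixes $P$. Comparing on $P$ and on $\cY$ gives $\Psi\Phi=\beta\iota_2^2$. On any finite subset of $\cY$, the map $\iota_2^2$ agrees with an eigenvalue-preserving permutation of $\cY$. Such permutations induce elements of $\cG$, which proves the claim.

\medskip\noindent
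\underline{\textbf{Step 4:}} \emph{Intertwining.} By Steps 2 and 3, for any $\Phi_0\in\cG'\Phi$ there is $\Psi_0\in\cG\Psi$ with $\Psi_0\Phi_0$ arbitrarily close to the identity on a given finite set. The symmetric statement also holds. We can therefore choose recursively $\Phi_n\in\cG'\Phi$, $\Psi_n\in\cG\Psi$, and increasing finite sets $F_n\subset\cB$, $F_n'\subset\cB'$ with dense unions, such that $\Phi_n(F_n)\subset F_n'$, $\Psi_n(F_n')\subset F_{n+1}$, and
\[
\|\Psi_n\Phi_n(b)-b\|<2^{-n}\quad(b\in F_n),\qquad \|\Phi_{n+1}\Psi_n(b)-b\|<2^{-n}\quad(b\in F_n').
\]
By Elliott's argument \cite[Section 2.3]{Ror}, $\Phi_n$ and $\Psi_n$ converge pointwise to mutually inverse isomorphisms. The limit $\Theta=\lim\Phi_n$ preserves the states. It induces $\theta$, because close projections are equivalent.

Finally, extend the list $([q_n])$ by infinitely many classes of positive trace so that the total trace is $L$. Lemma~\ref{lem:frame} gives orthogonal projections $\tilde q_n\in\cB\cap\cJ$ with $[\tilde q_n]=[q_n]$. Choose partial isometries in $\cJ$ from $q_n$ to $\tilde q_n$, and in $\cJ'$ from $\Theta(\tilde q_n)$ to $q_n'$. Let $w$ and $w'$ be their strong sums, which have eigenvalue $1$. Then $\Ad w'\circ\Theta\circ\Ad w$ maps each $q_kBq_n$ onto $q'_kB'q'_n$ and is the required isomorphism.
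\end{proof}

\subsection{The payoff}

We first return to von Neumann algebras.

\begin{thm}\label{thm:vN}
Let $\Gamma$ be a countable connected weighted graph with $H\neq\{1\}$, and let $m$ be any mass function. Then
\[
\cM(\Gamma,\mu)=z\cM\oplus\bigoplus_{\gamma(v)<1}\C r_v,\qquad r_v\leq p_v,\qquad \vphi(r_v)=m_v(1-\gamma(v)),
\]
and $z\cM\cong T_H$. Moreover, $(z\cM,\vphi^z)\cong(T_H,\vphi_H)$ if and only if $m$ is admissible.
\end{thm}

\begin{proof}
The decomposition \eqref{eq:atoms} does not depend on $m$. Let $m$ be admissible. Lemma~\ref{lem:model} with all $I_v=\{o\}$, followed by (F7), gives $(p_+\cM p_+,\vphi^{p_+})\cong(T_H,\vphi_H)$.

For $u_j$ as in Lemma~\ref{lem:GS}, choose $a_k\in p_+\cS$ of eigenvalue $h_{e_j}$ with $\sum a_k^*a_k=u_j^*u_j$, using Lemma~\ref{lem:full}. Then $a_ku_j^*\in p_+\cM^\vphi$ and $u_ju_j^*=\sum_k(a_ku_j^*)^*(a_ku_j^*)$. Hence $p_+$ has central support $z$ both in $\cM^\vphi$ and in $\cM$, and (F8) applies.

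Conversely, each $h_e$ is an eigenvalue of $\vphi^z$, whereas the eigenvalues of $\vphi_H$ lie in $H$.
\end{proof}

\begin{thm}\label{thm:model}
Suppose $V$ is finite, $\gamma(v)>1$ for all $v$, and $m$ is admissible with total mass $1$. Then
\[
(\cS(\Gamma,\mu),\vphi)\cong(\C^V,\vphi)*(\cA_H,\vphi_H),
\]
by an isomorphism fixing $\C^V$, where the free product is the reduced C*-free product.

In particular, let $(U_t)$ be a non-trivial almost periodic orthogonal representation of $\R$ on a separable space. Its free Araki--Woods C*-algebra with the free quasi-free state is isomorphic to $(\cA_H,\vphi_H)$, where $H$ is generated by those $h$ for which the character $t\mapsto h^{it}$ occurs in $U$.
\end{thm}

\begin{proof}
Apply Lemma~\ref{lem:model} with $P=\C^V$. For the second statement, decompose $U$ into one- and two-dimensional summands. This exhibits its C*-algebra as that of a one-vertex graph having a loop of weight greater than $1$.
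\end{proof}

We now come to the main result. Recall that $\vphi(r_v)=m_v(1-\gamma(v))$ for $v\in V_-$ and that $[z]$ is given by \eqref{eq:unit}. Thus every condition below is expressed in terms of the graphs.

\begin{thm}\label{thm:main}
Let $\Gamma$ and $\Gamma'$ be countable connected weighted graphs with non-trivial groups $H,H'$ and admissible mass functions. Then
\[
(\cS(\Gamma,\mu),\vphi)\cong(\cS(\Gamma',\mu'),\vphi')
\]
if and only if the following hold.
\begin{enumerate}[(1)]
\item $H=H'$, $\sum m_v=\sum m'_v$, and $V,V'$ are both finite or both infinite.
\item There is a bijection $v\mapsto v'$ of $V_-$ onto $V'_-$ which matches split vertices with split vertices and essential with essential, preserves the numbers $\vphi(r_v)$, and satisfies $m_v-m'_{v'}\in\tau(K)$ for essential $v$.
\item There is a $\Z[H]$-module isomorphism $\theta\colon K\to K'$ with $\tau'\theta=\tau$, which also satisfies $\theta[z]=[z']$ if $V$ is finite and has no essential vertices.
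\end{enumerate}
\end{thm}

\begin{proof}
\emph{Necessity.} Let $\Theta$ be an isomorphism, extended to $\cM$. The eigenvalues of $\vphi$ form the group $H$, and $\cS$ is unital exactly when $V$ is finite. This gives (1).

For $v\in V_+$ the algebra $p_v\cJ p_v\subset\cS$ is simple and infinite-dimensional. So every character of $\cS$ vanishes on these $p_v$, and hence on all edges. Since $\cS/\cI\cong c_0(V_-)$, the ideal $\cI$ is the common kernel of the characters. Thus $\Theta(\cI)=\cI'$ and $\Theta(z)=z'$. The restriction of $\Theta\otimes\id$ to $\cJ$ induces a map $\theta$ as in (3).

The isomorphism of quotients gives a bijection with $\Theta(p_v)-p_{v'}\in\cI'$ for $v\in V_-$. Multiplying by $1-z'$ gives $\Theta(r_v)=r_{v'}$. Multiplying by $z'$ shows that $zp_v\in\cI$ if and only if $z'p_{v'}\in\cI'$, so split vertices correspond. By exactness, $[\Theta(p_v)]-[p_{v'}]\in K_0(\cC')$ comes from $K_0(\cJ')$. Taking traces gives $m_v-m'_{v'}\in\tau'(K')=\tau(K)$.

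\medskip\noindent
\emph{Sufficiency.} Conditions (1) and (2) give $\vphi(z)=\vphi'(z')$. We construct frames of $\cI$ and $\cI'$ whose classes correspond under $\theta$.

For each essential $v$, choose $\delta_v\in K$ with
\[
\tau(\delta_v)=m_v-m'_{v'}=\vphi(zp_v)-\vphi'(z'p_{v'}).
\]
By density, choose $k_v\in K$ with $\max(0,\tau(\delta_v))<\tau(k_v)<\vphi(zp_v)$, and put $k_v'=\theta(k_v-\delta_v)$. Lemma~\ref{lem:frame} gives frames
\[
\{q_v\}\cup\{q_{v,n}\}_{n\geq1}\ \text{ of }p_v\cI p_v,\qquad \{q'_v\}\cup\{q'_{v,n}\}_{n\geq1}\ \text{ of }p_{v'}\cI'p_{v'},
\]
with $[q_v]=k_v$, $[q'_v]=k_v'$ and $[q'_{v,n}]=\theta[q_{v,n}]$. Let $B_0$ be the piece whose frame consists of the $q_v$ for essential $v$ and the $zp_v$ for all other $v\in V$. Define $B_0'$ similarly. These two pieces have the same mass.

\smallskip\noindent
\underline{\textbf{Case 1:}} $V$ is infinite. Both pieces are non-unital, so Lemma~\ref{lem:frame} gives them new frames with corresponding classes.

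\smallskip\noindent
\underline{\textbf{Case 2:}} $V$ is finite. We use the units $b,b'$ of $B_0,B_0'$ as one-element frames. If there are no essential vertices, then $\theta[b]=[b']$ by (3). Otherwise $\theta[b]-[b']\in\ker\tau'$. Add this element to one of the $k'_v$ and choose the frame of that $p_{v'}\cI'p_{v'}$ again. No trace changes, and now $\theta[b]=[b']$.

\smallskip
In both cases, adjoining the $q_{v,n}$ and $q'_{v,n}$ gives corresponding frames of $\cI$ and $\cI'$. Proposition~\ref{prop:lift} gives an isomorphism $\Theta\colon(\cI,\vphi)\to(\cI',\vphi')$ with $\Theta(q_{v,n})=q'_{v,n}$. Extend it normally to $z\cM$, and then to $\cM$ by $r_v\mapsto r_{v'}$. The extension preserves the functionals by (2).

The algebra $\cS$ is generated by $\cI$, the projections $r_v$ for split $v$, and the projections $p_v-q_v=r_v+\sum_nq_{v,n}$ for essential $v$. These are sent to the corresponding generators of $\cS'$. Hence $\Theta(\cS)=\cS'$.
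\end{proof}

\begin{rem}
The C*-algebras remember more than their weak closures. For fixed $H$, take two-vertex graphs as in Theorem~\ref{thm:model} with masses $t$ and $1-t$. All have weak closure $(T_H,\vphi_H)$. The countable group $\tau(K)$ contains $t$, so they fall into continuum many state-preserving isomorphism classes.

Also, $(\cI,\vphi^z)\cong(\cA_H,\vphi_H)$ only if $|V|=1$. Such an isomorphism forces $\cI$ to be unital and $[z]$ to generate the module $K$. Applying $[h]v\mapsto1$ to \eqref{eq:unit} then gives $|V_+|=1$ and $V_-=\emptyset$. So the literal C*-analogue of \eqref{eq:HN} holds exactly for one-vertex graphs.
\end{rem}

Finally, we remove the admissibility assumption. A \emph{rescaling} of a mass function $m$ is a map $g\colon V\to[1,\infty)$ such that $m/g$ is admissible and distinct values of $g$ lie in distinct cosets of $H$. To obtain one, divide $m$ by any admissible mass function and choose a representative in $[1,\infty)$ for each coset that occurs. For $c\in g(V)$ put $z_c=z\sum_{g(v)=c}p_v$.

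\begin{thm}\label{thm:allmasses}
Let $\Gamma,\Gamma'$ be as in Theorem~\ref{thm:main}, but with arbitrary mass functions. Then $(\cS,\vphi)\cong(\cS',\vphi')$ if and only if $H=H'$ and there are rescalings $g,g'$ with the same range for which the following hold. Here $(K,\tau)$ and $(K',\tau')$ are formed from $m/g$ and $m'/g'$.
\begin{enumerate}[(1)]
\item For each $c$, $\vphi(z_c)=\vphi'(z'_c)$, and $g^{-1}(c)$, $g'^{-1}(c)$ are both finite or both infinite.
\item There is a bijection $V_-\to V'_-$ preserving splitness and the numbers $\vphi(r_v)$, such that $g(v)=g'(v')$ and $m_v-m'_{v'}\in g(v)\tau(K)$ for essential $v$.
\item There is a $\Z[H]$-module isomorphism $\theta\colon K\to K'$ with $\tau'\theta=\tau$, and $\theta[z_c]=[z'_c]$ whenever $z_c\in\cI$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\vphi_0$ be the functional of $m/g$, so that $\vphi=\sum_cc\,\vphi_0(z_c\,\cdot\,z_c)$ on $z\cM$. For sufficiency, carry out the construction of frames in Theorem~\ref{thm:main} separately under each $z_c$, and apply Proposition~\ref{prop:lift} to their union. The resulting isomorphism $\cI\to\cI'$ preserves $\vphi_0$ and sends each $z_c$ to $z_c'$, so it preserves $\vphi$. It extends to $\cS$ as before.

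Conversely, let $\Theta$ be an isomorphism and choose any rescalings. As before, $\Theta(\cI)=\cI'$, and there is a bijection of $V_-$ onto $V'_-$ with $\Theta(p_v)-p_{v'}\in\cI'$ which preserves splitness and $\vphi(r_v)$.

By Theorem~\ref{thm:vN}, $(z\cM)^{\vphi_0}$ is a factor. Hence the $\vphi$-eigenvalues occurring in $z_c\cM z_d$ form exactly the coset $(c/d)H$, and the $z_c$ are the minimal central projections of $(z\cM)^\vphi$. It follows that $\Theta(z_c)=z'_{c'}$ for a bijection $c\mapsto c'$, that $H=H'$, and that $c'/c$ is constant modulo $H$. Replacing each value $c'$ of $g'$ by $c$ gives another rescaling. With this choice, $\Theta|_\cI$ preserves the rescaled functionals and induces $\theta$ as in (3). Condition (1) holds because $g^{-1}(c)$ is finite exactly when $z_c\in z\cS$.

Let $v$ be essential. If $g(v)\neq g'(v')$, then $\Theta(zp_v)$ and $z'p_{v'}$ are orthogonal projections with difference in $\cI'$. This forces $z'p_{v'}\in\cI'$, which is false. So $g(v)=g'(v')$, and the $K_0$ argument of Theorem~\ref{thm:main} gives $(m_v-m'_{v'})/g(v)\in\tau(K)$.
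\end{proof}

\section*{Appendix}

\subsection*{Subfactors from infinite graphs}

Jones and Penneys \cite{JP} construct discrete subfactors from connected weighted graphs with $\gamma(v)=\delta\geq2$ for all $v$. The Appendix of \cite{HN} identifies the ambient factor and its state with $(p_v\cM p_v,\vphi^{p_v})$ by comparing moments, and this comparison does not use finiteness of the graph. Theorem~\ref{thm:vN} and (F8) therefore show that the ambient factor is $(T_H,\vphi_H)$ whenever $H\neq\{1\}$, for infinite graphs as well.

\begin{thebibliography}{NSS02}\small
\bibitem[CEI08]{CEI} K. T. Coward, G. A. Elliott and C. Ivanescu, \emph{The Cuntz semigroup as an invariant for C*-algebras}, J. Reine Angew. Math. 623 (2008).
\bibitem[Dyk99]{Dyk} K. Dykema, \emph{Simplicity and the stable rank of some free product C*-algebras}, Trans. Amer. Math. Soc. 351 (1999).
\bibitem[Har17]{Har} M. Hartglass, \emph{Free product C*-algebras associated to graphs, free differentials, and laws of loops}, arXiv:1509.02553.
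\bibitem[HN18a]{HN} M. Hartglass and B. Nelson, \emph{Non-tracial free graph von Neumann algebras}, arXiv:1810.01922.
\bibitem[HN18b]{HN2} M. Hartglass and B. Nelson, \emph{Free products of finite-dimensional and other von Neumann algebras in terms of free Araki--Woods factors}, arXiv:1810.01924.
\bibitem[HP14]{HP} M. Hartglass and D. Penneys, \emph{C*-algebras from planar algebras I}, arXiv:1401.2485.
\bibitem[HiP26]{HiP} I. Hirshberg and N. C. Phillips, \emph{An isomorphism theorem for infinite reduced free products}, arXiv:2602.10220.
\bibitem[Hou07]{Hou} C. Houdayer, \emph{On some free products of von Neumann algebras which are free Araki--Woods factors}, Int. Math. Res. Not. (2007).
\bibitem[JP19]{JP} C. Jones and D. Penneys, \emph{Realizations of algebra objects and discrete subfactors}, Adv. Math. 350 (2019).
\bibitem[NSS02]{NSS} A. Nica, D. Shlyakhtenko and R. Speicher, \emph{Operator-valued distributions. I. Characterizations of freeness}, Int. Math. Res. Not. (2002).
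\bibitem[OAI26]{OAI} OpenAI, \emph{An isomorphism of the free group factors}, preprint, 2026, github.com/openai/math.
\bibitem[Rob23]{Rob} L. Robert, \emph{Selfless C*-algebras}, arXiv:2309.14188.
\bibitem[R{\o}r02]{Ror} M. R{\o}rdam, \emph{Classification of nuclear, simple C*-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002.
\bibitem[Shl97]{Shl97} D. Shlyakhtenko, \emph{Free quasi-free states}, Pacific J. Math. 177 (1997).
\bibitem[Shl99]{Shl99} D. Shlyakhtenko, \emph{$A$-valued semicircular systems}, J. Funct. Anal. 166 (1999).
\bibitem[Shl26]{Shl26} D. Shlyakhtenko, \emph{On the isomorphism of semicircular algebras}, arXiv:2610.19590.
\end{thebibliography}

\end{document}
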